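\documentclass[letterpaper,12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newcommand{\calE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Incomplete Information Robustness:\\ A Necessary and Sufficient Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An analyst who knows belief hierarchies only approximately can defend a prediction only if every nearby game has an equilibrium close to it. Morris and Ui formalize this requirement for belief-invariant Bayes correlated equilibria and show that maximizing a generalized potential is sufficient. We give a condition that is both necessary and sufficient, for every game in their framework and every set of equilibria. It asks for a recommendation rule, defined on the Lagrange multipliers of the obedience constraints, that satisfies a pointwise inequality. No finite test can replace it: whether a pure Nash equilibrium of a six-player game is robust is undecidable. Hence generalized potentials are not necessary. For extreme profiles of finite supermodular games with any number of actions, the condition reduces to a finite linear program. This answers, for finitely many states, a question of Morris and Ui about monotone potentials.
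\end{abstract}

\section{Introduction}

An analyst who writes down an incomplete information game seldom knows the players' belief hierarchies exactly. Nor does she know how types with the same hierarchy are correlated. Which of her predictions survive this ignorance? \citet{mu25} make the question precise. They call a set of belief-invariant Bayes correlated equilibria (BIBCE) robust if every nearby game has a BIBCE close to the set. Their main theorem says that the BIBCE maximizing a generalized potential form a robust set.

That theorem is silent when no suitable potential exists. What exactly does robustness require, and can the requirement be checked by a finite test such as a search for a potential? This paper answers both questions.

\subsection*{Motivating example}

Two players decide whether to invest. Investing costs $c\in(0,1/2)$ and returns $1$ if the opponent also invests. Joint investment is robust \citep{km97}. We sketch an argument for this fact that makes no use of higher-order beliefs.

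Take any game in which, with probability at least $1-\eps$, both players know that they have these payoffs. Maximizing the probability of joint investment over BIBCE is a linear program. Give each type a multiplier $\ell\ge0$ for the constraint that it be willing to invest when told to. The remaining constraints can be neutralized, as Section~\ref{sec:cert} explains.

Now tell a type with multiplier $\ell$ to invest with probability $x(\ell)=\min\{1,\kappa/\ell\}$, where $\kappa=1/(1-2c)$, and correlate the two instructions as strongly as possible. An instruction reveals nothing, because its distribution depends only on the recipient's multiplier. With $x_i=x(\ell_i)$, the Lagrangian at a type profile is at least
\[
\min\{x_1,x_2\}+\sum_{i=1,2}\ell_i\big(\min\{x_1,x_2\}-cx_i\big)\ \ge\ 1 .
\]
Indeed, if both multipliers are at most $\kappa$, the first term is $1$ and the sum is nonnegative. Otherwise the sum is at least $\kappa-2c\kappa=1$. At a profile where some player has other payoffs, the Lagrangian is at least $-c\kappa$. These bounds hold for all multipliers. By duality, some BIBCE yields joint investment with probability at least $1-(1+c\kappa)\eps$.

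The function $x$ does not depend on the nearby game, and one inequality handles all nearby games at once. We call such an object a certificate.

\subsection*{Main contribution}

Theorem~\ref{thm:main} shows that certificates are not only sufficient for robustness but also necessary. It covers every game of \citet{mu25}, with countably many types and states, and every set of BIBCE, convex or not. A certificate also gives an error bound that is linear in $\eps$.

A certificate is an infinite-dimensional object, whereas a generalized potential of a complete information game is a finite list of numbers. One would therefore most like to have a converse of the Morris--Ui theorem, or some other finite criterion. Theorem~\ref{thm:undec} rules out both. No algorithm decides whether a given pure Nash equilibrium is robust, even for complete information games of one fixed size. It follows that some robust equilibria are not selected by any generalized potential.

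Supermodularity restores finiteness. Theorem~\ref{thm:super} shows that the largest profile of a finite supermodular game is robust if and only if it uniquely maximizes a \emph{path potential}. This can be checked by linear programming. The result allows any number of actions, allows incomplete information, and needs no genericity assumption. As a corollary, with finitely many states and a mild nondegeneracy condition, robustness under every prior in a binary-action game requires a monotone potential whose weights do not vary with the state. \citet[Section 6.2]{mu25} left this question open.

\subsection*{Related literature}

Robustness was introduced by \citet{km97} for complete information games, with Bayes Nash equilibrium (BNE) as the solution concept in nearby games. \citet{ui01} and \citet{mu05} developed the potential method. \citet{pram19} allowed correlation in nearby games, and \citet{mu25}, building on \citet{liu15}, extended the theory to incomplete information and BIBCE. The choice of solution concept matters: \citet{hu26} show that a unique potential maximizer can fail to be robust under BNE.

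The exact characterizations known to us concern binary-action supermodular games with complete information. \citet{ot20} prove that a monotone potential is necessary in generic games, and \citet{ot24} remove genericity for extreme profiles. \citet{mot24} characterize smallest-equilibrium implementation in binary-action games by sequential obedience. Our path potential is the dual of a many-action version of their condition, and the sufficiency half of Theorem~\ref{thm:super} follows the summation argument of these papers.

Several of our tools are borrowed. Reading obedience multipliers as transition rates goes back to \citet{hs89}, \citet{nm90} and \citet{my97}. Duality bounds that hold across all information structures are central to \citet{bd24}. Using Ramsey's theorem to make a rule depend only on the order of its inputs is a standard device \citep{msm85}. Theorem~\ref{thm:undec} is a reduction from the emptiness problem for probabilistic automata \citep{nh69,rote24}, and it uses a restart matrix in the manner of \citet{bt00}.

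\section{Model}

\subsection{Incomplete information games}

The framework is that of \citet{mu25}. The players are $I=\{1,\dots,n\}$, and $A=\prod_iA_i$ is a finite set of action profiles. A game $G=(T,\Theta,\pi,u)$ has at most countable sets of types $T=\prod_iT_i$ and states $\Theta=\prod_i\Theta_i$, a common prior $\pi$ on $\Omega=T\times\Theta$, and bounded payoffs $u_i:A\times\Theta\to\R$. The component $\theta_i$ names player $i$'s payoff function: $u_i(\cdot,\theta)=u_i(\cdot,\theta')$ exactly when $\theta_i=\theta_i'$.

We write $\omega=(t,\theta)$ and regard $\pi(\cdot|t_i)$ as a distribution on $\Omega$. In the analyst's model $G$, every $t_i$ and every $\theta_i$ has positive probability. This is the minimum representation of Morris and Ui and involves no loss. We do not need their assumption that $G$ is non-redundant.

\subsection{Belief-invariant Bayes correlated equilibrium}

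A decision rule is a map $\sigma:\Omega\to\Delta(A)$. Its outcome is $\sigma\circ\pi(a,\omega)=\sigma(a|\omega)\pi(\omega)$. The rule is \emph{belief-invariant} if, for each $i$, the marginal of $\sigma(\cdot|\omega)$ on $A_i$ depends only on $t_i$. The same term applies to rules with values in other product sets. The rule is \emph{obedient} if
\begin{equation}\label{eq:ob}
\sum_{a_{-i},t_{-i},\theta}\pi(t,\theta)\sigma(a|t,\theta)\big[u_i(a,\theta)-u_i((b,a_{-i}),\theta)\big]\ge0
\end{equation}
for all $i$, $t_i$ and $a_i,b\in A_i$. A BIBCE is a rule with both properties. The BIBCE form a convex set that contains all BNE. By the Kakutani--Fan--Glicksberg theorem a BNE exists, also when each type is confined to a nonempty subset of its actions.

\section{Robustness}\label{sec:rob}

Call two measures on $\Omega$ \emph{$\eps$-close} if they differ by at most $\eps$ on every subset.

\begin{definition}[\citealp{mu25}]\label{def:elab}
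A game $\bar G=(\bar T,\bar\Theta,\bar\pi,\bar u)$, together with surjections $\tau_i:\bar T_i\to T_i$, is an \emph{$\eps$-elaboration} of $G$ if the following hold.
\begin{enumerate}
\item $\Theta\subseteq\bar\Theta$, and $\bar u=u$ on $A\times\Theta$.
\item With probability at least $1-\eps$, all players' types are \emph{standard}. A type $\bar t_i$ is standard if it assigns probability one to $\bar\theta_i\in\Theta_i$, and \emph{perturbed} otherwise.
\item The measure $(t,\theta)\mapsto\bar\pi(\tau^{-1}(t),\theta)$ on $\Omega$ is $\eps$-close to $\pi$. For each $i$, with probability at least $1-\eps$, the measure $(t,\theta)\mapsto\bar\pi(\tau^{-1}(t),\theta|\bar t_i)$ is $\eps$-close to $\pi(\cdot|\tau_i(\bar t_i))$.
\end{enumerate}
\end{definition}

Fix maps $\phi_i:\bar\Theta_i\to\Theta_i$ that equal the identity on $\Theta_i$. In $\bar G$, let $\omega$ denote the random element $(\tau(\bar t),\phi(\bar\theta))$ of $\Omega$, and let $\bar\E$ denote expectation. The \emph{outcome} of a decision rule of $\bar G$ is the law of $(a,\omega)$. Morris and Ui discard the states outside $\Theta$ instead of projecting them. These states have mass at most $\eps$, so the next definition is equivalent to theirs.

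\begin{definition}
A set $\calE$ of BIBCE of $G$ is \emph{robust} if for every $\delta>0$ there is $\eps>0$ such that every $\eps$-elaboration has a BIBCE whose outcome $o$ satisfies $\|o-\sigma\circ\pi\|_1\le\delta$ for some $\sigma\in\calE$.
\end{definition}

We use the third part of Definition~\ref{def:elab} through the following estimate. Proofs not given in the text are in the appendix.

\begin{lemma}\label{lem:est}
In an $\eps$-elaboration, the law of $\omega$ is within $2\eps$ of $\pi$ in $\ell_1$. If $\psi:\bar T_i\times\Omega\to[-K,K]$ satisfies $\sum_\omega\pi(\omega|\tau_i(\bar t_i))\psi(\bar t_i,\omega)=0$ for all $\bar t_i$, then $|\bar\E\psi|\le3K\eps$.
\end{lemma}

An \emph{objective} is a finite family $w=(w^j)_{j\in J}$ of bounded functions on $A\times\Omega$. It assigns to an outcome $o$ the score $w[o]=\max_j w^j\cdot o$. It is \emph{linear} if $J$ is a singleton, in which case we drop $j$. The \emph{guarantee} of $w$ is
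\[
V(w)=\lim_{\eps\downarrow0}\ \inf_{\bar G}\ \sup_{o}\ w[o],
\]
where $\bar G$ ranges over $\eps$-elaborations and $o$ over BIBCE outcomes of $\bar G$. For a pure strategy profile $s$, let $\one_s$ be the indicator of $a=s(t)$.

\begin{lemma}\label{lem:sep}
A nonempty set $\calE$ of BIBCE is robust if and only if $V(w)\ge\inf_{\sigma\in\calE}w[\sigma\circ\pi]$ for every objective $w$. If $\calE$ is convex, linear objectives suffice. A pure strategy profile $s$ is a robust BIBCE if and only if $V(\one_s)=1$.
\end{lemma}

\section{Certificates}\label{sec:cert}

For a nonnegative matrix $L_i\in\R_+^{A_i\times A_i}$ and a function $f:A\to\R$, put
\[
L_if(a)=\sum_{b\in A_i}L_i(a_i,b)\big[f(a)-f(b,a_{-i})\big].
\]
If $L_i$ lists a type's multipliers for \eqref{eq:ob}, then $L_iu_i$ is that type's term in the Lagrangian.

The entries of $L_i$ can also be read as the transition rates of a Markov chain on $A_i$. If $a_i$ is drawn from a stationary distribution of this chain, independently of $a_{-i}$, then $L_if$ has mean zero for every $f$. Such a \emph{stationary draw} neutralizes a player's constraints whatever the payoffs are.

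Fix an objective $w=(w^j)_{j\in J}$. A \emph{label} $z_i$ for player $i$ consists of nonnegative matrices $(L_i^j)_{j\in J}$ and a flag, either ``standard'' or ``perturbed.'' Let $Z_i$ be the set of labels and $Z=\prod_iZ_i$. Let $S(z)$ be the set of players whose flag is standard.

\begin{definition}
A \emph{certificate} for $w$ with \emph{value} $v$ and \emph{bound} $K$ consists of a rule $\mu:Z\times\Omega\to\Delta(J\times A)$ and functions $h:\Omega\to[-K,K]$ and $\psi_i:Z_i\times\Omega\to[-K,K]$ with the following properties.
\begin{enumerate}
\item[(C1)] The marginal of $\mu(\cdot|z,\omega)$ on $J$ is constant. Its marginal on $J\times A_i$ depends only on $(z_i,t_i)$.
\item[(C2)] If $i\notin S(z)$, then $\sum_{j,a}\mu(j,a|z,\omega)L_i^jf(a)=0$ for all $f:A\to\R$.
\item[(C3)] $\E_\pi h=v$, and $\E_\pi[\psi_i(z_i,\cdot)\,|\,t_i]=0$ for all $i$, $z_i$ and $t_i$.
\item[(C4)] For all $z$ and $\omega$,
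\[
\sum_{j,a}\mu(j,a|z,\omega)\Big[w^j(a,\omega)+\sum_{i\in S(z)}L_i^ju_i(a,\theta)\Big]\ge h(\omega)+\sum_{i\in I}\psi_i(z_i,\omega)-K\one_{\{S(z)\ne I\}}.
\]
\end{enumerate}
\end{definition}

The definition refers only to $G$ and $w$. For a linear objective in a complete information game, $h=v$ and $\psi_i=0$. Condition (C4) then says that the Lagrangian is at least $v$ when all flags are standard and is uniformly bounded below otherwise, as in the motivating example.

\begin{remark}
Suppose that a complete information game has a potential $\Phi$ whose unique maximizer $a^*$ exceeds all other profiles by at least $1/r$. Start the standard players at $a^*$ and the others at stationary draws. Run the chains $L_i$ independently until a common exponential time with rate $r$. Let $\nu$ and $\mu$ be the initial and final laws. Then (C1) and (C2) hold, and
\[
\mu\cdot\sum_{i\in S(z)}L_iu_i=\mu\cdot\sum_{i\in I}L_i\Phi=r(\nu-\mu)\cdot\Phi .
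\]
The right side is uniformly bounded, and it is at least $1-\mu(a^*)$ when $S(z)=I$. So $\mu$ gives a certificate for $\one_{a^*}$ with value $1$.
\end{remark}

\section{Main results}\label{sec:main}

\subsection{Characterization of robust sets}

\begin{theorem}\label{thm:main}
A nonempty set $\calE$ of BIBCE is robust if and only if every objective $w$ has a certificate with value $v$ for every $v<\inf_{\sigma\in\calE}w[\sigma\circ\pi]$. If $\calE$ is convex, it suffices to check linear objectives. If $\calE$ consists of one pure strategy profile $s$, it suffices to check $\one_s$.
\end{theorem}

The theorem follows from Lemma~\ref{lem:sep} and the next result, which shows that $V(w)$ is the supremum of the values of certificates.

\begin{proposition}\label{prop:dual}
(i) If $w$ has a certificate with value $v$ and bound $K$, then every $\eps$-elaboration has a BIBCE outcome $o$ with $w[o]\ge v-3(n+1)K\eps$.

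(ii) For every $v<V(w)$, there is a certificate for $w$ with value $v$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:dual}}

Both parts use the following principle \citep{fan57}. Consider a family of continuous affine functions on a nonempty compact convex set. If every finite nonnegative combination of them is nonnegative at some point, then all of them are nonnegative at one common point. Our sets carry the product topology. Every infinite sum below has bounded terms and summable weights, and is therefore continuous.

\begin{proof}[Proof of (i)]
Fix an $\eps$-elaboration and let $c=v-3(n+1)K\eps$. Let $X$ be the compact convex set of maps $\nu:\bar T\times\bar\Theta\to\Delta(J\times A)$ whose marginal on $J$ is constant and whose marginal on $J\times A_i$ depends only on $\bar t_i$. Consider two kinds of functions on $X$. The first are the left sides of \eqref{eq:ob} in $\bar G$, with $\nu(j,\cdot|\cdot)$ in place of $\sigma$, one for each $(i,\bar t_i,j,a_i,b)$. The second is
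\[
W(\nu)=\bar\E\sum_{j,a}\nu(j,a|\bar t,\bar\theta)\,w^j(a,\omega)-c .
\]

Take a finite nonnegative combination. If $W$ has weight zero, a BNE paired with any fixed $j$ makes the combination nonnegative. Otherwise normalize the weight of $W$ to one. The other weights define matrices $L_i^j(\bar t_i)$. Let $z_i(\bar t_i)$ consist of these matrices and the flag that records whether $\bar t_i$ is standard. Put $\nu(\cdot|\bar t,\bar\theta)=\mu(\cdot|z(\bar t),\omega)$, which lies in $X$ by (C1). At this $\nu$, the combination equals
\[
\bar\E\sum_{j,a}\mu(j,a|z(\bar t),\omega)\Big[w^j(a,\omega)+\sum_{i\in I}L_i^j\bar u_i(a,\bar\theta)\Big]-c .
\]
The terms of perturbed types vanish by (C2). For standard types, $\bar u_i(\cdot,\bar\theta)=u_i(\cdot,\phi(\bar\theta))$ almost surely. By (C3), (C4) and Lemma~\ref{lem:est}, the expression is at least
\[
(v-2K\eps)-3nK\eps-K\eps-c=0 .
\]

Hence some $\nu\in X$ makes all the functions nonnegative. Conditional on any $j$ of positive probability, $\nu$ is a BIBCE. Since $W(\nu)\ge0$, for at least one such $j$ the outcome $o$ satisfies $w^j\cdot o\ge c$.
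\end{proof}

\begin{proof}[Proof of (ii)]
Choose $\eps\in(0,1]$ such that every $\eps$-elaboration has a BIBCE with score at least $v$. Let $\|w\|=\sup|w^j(a,\omega)|$ and fix $K>8(|v|+\|w\|)/\eps^2$. Let $X$ be the compact convex set of triples $(\mu,h,\psi)$ that are bounded by $K$ and satisfy (C1) and (C3).

For each $z$, $\omega$ and $f=(f_i)_{i\notin S(z)}$ with $f_i:A\to\R$, consider the inequality obtained from (C4) by adding $\sum_{i\notin S(z)}L_i^jf_i(a)$ inside the bracket. Since $f$ is arbitrary, a point of $X$ that satisfies all these inequalities satisfies (C2) and (C4). It therefore suffices to satisfy their average under any finitely supported distribution $P$ on triples $(z,\omega,f)$. The inequality is affine in $f$, so we may replace $f$ by its conditional mean $f(z,\omega)$ and regard $P$ as a distribution on $Z\times\Omega$.

\medskip\noindent\textbf{Step 1: choosing $h$ and $\psi$.} With $t_i$ denoting the relevant component of $\omega$, define
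\[
r_0(\omega)=P(\omega)-\pi(\omega),\qquad r_i(z_i,\omega)=P(z_i,\omega)-P(z_i,t_i)\pi(\omega|t_i),
\]
and let $D=P(S(z)\ne I)+\sum_{i=0}^n\|r_i\|_1$. Let $\chi_i$ be the sign of $r_i$, and put
\[
h=v-\tfrac K4\big(\chi_0-\E_\pi\chi_0\big),\qquad
\psi_i(z_i,\omega)=-\tfrac K4\big(\chi_i(z_i,\omega)-\E_\pi[\chi_i(z_i,\cdot)|t_i]\big).
\]
These functions are bounded by $K$ and satisfy (C3). Moreover, $\E_Ph=v-\frac K4\|r_0\|_1$ and $\E_P\psi_i=-\frac K4\|r_i\|_1$. So the average of the right sides is at most $v-KD/4$.

\medskip\noindent\textbf{Step 2: turning $P$ into a game.} Let player $i$'s types be the pairs $(z_i,t_i)$, where $z_i$ occurs under $P$ and $t_i\in T_i$, and let $\tau_i(z_i,t_i)=t_i$. Draw $(z,\omega)$ from $P$. If $i\in S(z)$, put $\bar\theta_i=\theta_i$. Otherwise let $\bar\theta_i$ be a new state whose payoff function is $f_i(z,\omega)$ plus a constant. The constants, which do not affect $L_i^jf_i$, are chosen to make these payoff functions distinct from one another and from those of $G$.

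If $D\le\eps^2$, this game is an $\eps$-elaboration. Indeed, $P(S(z)\neq I)\le D$. The first measure in part 3 of Definition~\ref{def:elab} is $\omega\mapsto P(S(z)=I,\omega)$, which is within $D$ of $\pi$ in $\ell_1$. For each $i$, the expected $\ell_1$ distance between the two conditional measures is at most $P(S(z)\ne I)+\|r_i\|_1\le D$. By Markov's inequality, this distance exceeds $\eps$ with probability at most $\eps$.

\medskip\noindent\textbf{Step 3: choosing $\mu$.} If $D\le\eps^2$, choose a BIBCE of this game and an index $j$ such that its outcome satisfies $w^j\cdot o\ge v$. Otherwise choose any BIBCE and any $j$. On the support of $P$, let $\mu$ select this $j$ and follow the BIBCE. Elsewhere, let $\mu$ select $j$ and use the product of the individual marginals, with a fixed arbitrary marginal for labels that do not occur. Then (C1) holds.

By obedience, the terms involving $L_i^j$ have a nonnegative average. If $D\le\eps^2$, the average of $w^j$ is at least $v-2\|w\|D$, because $\phi(\bar\theta)=\theta$ whenever $S(z)=I$. If $D>\eps^2$, it is at least $-\|w\|$. In both cases it is at least $v-KD/4$ by the choice of $K$, so the averaged inequality holds.
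\end{proof}

\subsection{No finite criterion exists}

\begin{theorem}\label{thm:undec}
There are a finite set $A$ of action profiles for six players and a profile $a^*\in A$ with the following property. No algorithm decides, given a complete information game on $A$ with rational payoffs in which $a^*$ is a Nash equilibrium, whether $a^*$ is robust.
\end{theorem}

In the proof, the direction of a player's multiplier vector is the state distribution of a probabilistic automaton. Payoffs are calibrated so that (C4) is tight only when three players' directions are the successors of the fourth player's direction. A certificate must then be strictly superharmonic along the automaton's transitions, which is possible exactly when some word is accepted.

To compare this with the potential method, recall the definitions of \citet{mu05,mu25} for complete information. Each $A_i$ is covered by a family $\mathcal A_i$ of nonempty subsets. A function $F:\prod_i\mathcal A_i\to\R$ is a \emph{generalized potential} if, for every belief over pairs $(a_{-i},X_{-i})$ with $a_{-i}\in X_{-i}$, each $X_i\in\mathcal A_i$ that maximizes the expectation of $F$ contains a best response. Consider the distributions over pairs $(a,X)$ with $a\in X$ that maximize the expectation of $F$ and are obedient given $(a_i,X_i)$. Their marginals on $A$ form the set $\calE^F$. Theorem 1 of \citet{mu25} states that $\calE^F$ is nonempty and robust.

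\begin{corollary}\label{cor:gp}
There are a complete information game, a product set $B\subset A$ and a robust pure Nash equilibrium $a^*\in B$ such that, for every generalized potential $F$ on any coverings, $\calE^F$ contains a distribution that is not supported on $B$.
\end{corollary}

Thus $a^*$ is not selected by any generalized potential. Even the set of all correlated equilibria supported on $B$, which is robust, contains no set $\calE^F$.

\section{Supermodular games}\label{sec:super}

\subsection{Many-action supermodular games}

Let $T$ and $\Theta$ be finite and let $A_i=\{0,\dots,m_i\}$. Assume that $G$ is supermodular: for $b>c$, the difference $u_i((b,a_{-i}),\theta)-u_i((c,a_{-i}),\theta)$ is nondecreasing in $a_{-i}$.

A \emph{plan} $p_i$ specifies an end point $e(p_i)\in A_i$ and, for each $b>e(p_i)$, an alternative action $c_b<b$. It records which actions a type eliminates from above and what it compares them with. Write
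\[
d_i^b(a_{-i},\theta)=u_i((b,a_{-i}),\theta)-u_i((c_b,a_{-i}),\theta),
\]
leaving the dependence on $p_i$ implicit. We admit a plan only if some $\beta\in\Delta(\Theta)$ satisfies $\E_\beta\, d_i^b(0_{-i},\theta)<0$ for all $b>e(p_i)$. The \emph{empty plan}, with $e(p_i)=m_i$, is always admitted.

A \emph{descent} for a plan profile $p$ is an ordering of the steps $(i,b)$, $b>e(p_i)$, in which each player's steps appear in decreasing order of $b$. Starting from the largest profile, step $(i,b)$ lowers player $i$'s action from $b$ to $b-1$. Let $a^{ib}$ be the profile just before this step. Given weights $\lambda_i(b,p_i,t_i)\ge0$, define the \emph{path potential}
\[
F_\lambda(p,\omega)=-\min_{\text{descents}}\ \sum_{(i,b)}\lambda_i(b,p_i,t_i)\,d_i^b(a^{ib}_{-i},\theta).
\]
It equals zero when all plans are empty. Let $\mathcal R$ be the set of belief-invariant rules that assign to each $\omega$ a distribution over profiles of admitted plans. We identify rules that agree on the support of $\pi$.

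\begin{theorem}\label{thm:super}
(i) If a linear objective $w$ is nondecreasing in $a$, then
\[
V(w)=\max_{\lambda\ge0}\ \min_{\rho\in\mathcal R}\ \E_{\rho\circ\pi}\big[w(e(p),\omega)-F_\lambda(p,\omega)\big],
\]
which is the value of a finite linear program. Moreover, there is a constant $C$ such that every $\eps$-elaboration has a BNE with score at least $V(w)-C\eps$.

(ii) The profile in which every type plays its largest action is a robust BIBCE if and only if, for some $\lambda\ge0$, the rule that always selects the empty plans is the unique maximizer of $\E_{\rho\circ\pi}F_\lambda$ over $\mathcal R$.
\end{theorem}

Reversing the orders gives the same result for the smallest profile. By part (i), robustness of an extreme profile does not depend on whether nearby games are solved by BIBCE or by BNE.

The main difficulty is that a type with several steps could learn about its opponents from the gaps between its own steps. Ramsey's theorem removes this dependence from the certificate, so that only the order of the steps matters.

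\subsection{Binary-action supermodular games}

Let $A_i=\{0,1\}$ and $d_i(a_{-i},\theta)=u_i((1,a_{-i}),\theta)-u_i((0,a_{-i}),\theta)$. A \emph{monotone potential} is a function $\Phi:A\times\Theta\to\R$ such that $\Phi(\one,\theta)>\Phi(a,\theta)$ for all $a\ne\one$ and
\[
\lambda_i\,d_i(a_{-i},\theta)\ge\Phi((1,a_{-i}),\theta)-\Phi((0,a_{-i}),\theta)
\]
for constants $\lambda_i>0$ that do not depend on $\theta$. \citet[Section 6.2]{mu25} show that it makes $\one$ robust under every prior, and they ask whether the converse holds. Here $T$, $\Theta$ and $u$ are fixed, and the prior need not have full support.

\begin{corollary}\label{cor:mp}
Consider a binary-action supermodular game in which $\Theta$ is finite, each player has at least two types, and $d_i(0_{-i},\theta)\ne0$ for all $i$ and $\theta$. Then $\one$ is robust under every prior if and only if there is a monotone potential.
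\end{corollary}

Some nondegeneracy is needed. If all payoffs are zero, $\one$ is robust under every prior but no monotone potential exists.

\section{Discussion}

\subsection{Robustness under Bayes Nash equilibrium}

Every BNE is a BIBCE, so certificates are necessary for robustness in the sense of \citet{km97}. They are not sufficient in general: the unique potential maximizer in the example of \citet{hu26} has the certificate of Remark 1. For extreme profiles of supermodular games the two notions agree, so Theorem~\ref{thm:super} also characterizes Kajii--Morris robustness of these profiles with any number of actions.

\subsection{What remains open}

The games behind Theorem~\ref{thm:undec} have two indifferent players, and the proof of Corollary~\ref{cor:gp} does not identify a particular game. We do not know whether robustness is decidable for strict equilibria or for two-player games. For non-extreme equilibria of supermodular games, Theorem~\ref{thm:main} applies, but we have not reduced it to a finite program.

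\appendix
\begin{center}\Large\textbf{Appendix}\end{center}

\section{Proofs for Section \ref{sec:rob}}

\subsection{Proof of Lemma \ref{lem:est}}

The law $\nu$ of $\omega$ dominates the measure $(t,\theta)\mapsto\bar\pi(\tau^{-1}(t),\theta)$. Hence $\|\nu-\pi\|_1=2\sup_E(\pi(E)-\nu(E))\le2\eps$. The same argument applies conditionally on each type whose beliefs are $\eps$-close, and gives $|\bar\E[\psi|\bar t_i]|\le2K\eps$. The remaining types have probability at most $\eps$ and contribute at most $K\eps$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:sep}}

Scores are Lipschitz in $\ell_1$, so robustness implies the inequalities. Conversely, suppose that $\calE$ is not robust, and let $Q=\{\sigma\circ\pi\mid\sigma\in\calE\}$. There are $\delta>0$ and $\eps_k$-elaborations, with $\eps_k\to0$, whose convex sets $O_k$ of BIBCE outcomes are at distance at least $\delta$ from $Q$.

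The set $Q$ is totally bounded, because $A$ is finite and all its members have marginal $\pi$. Choose a finite $\delta/4$-net $(o^j)_{j\in J}$ in $Q$. By separation in $\ell_1$, there are functions $g^{kj}:A\times\Omega\to[-1,1]$ with $g^{kj}\cdot(o^j-o)\ge\delta$ for all $o\in O_k$. Along a subsequence, $g^{kj}\to g^j$ pointwise. By Lemma~\ref{lem:est} and dominated convergence,
\[
\sup_{o\in O_k\cup Q}\big|(g^{kj}-g^j)\cdot o\big|\to0 .
\]
Put $w^j=g^j-g^j\cdot o^j$. Then $w[o]\ge-\delta/4$ on $Q$, whereas $V(w)\le-\delta$.

If $Q$ is convex, separate $O_k$ from all of $Q$ by a single function $g^k$. The same argument gives a limit $g$ with $V(g)\le\inf_{o\in Q}g\cdot o-\delta$.

Finally, if $\one_s[o]\ge1-\eta$ in an $\eps$-elaboration, then $\|o-s\circ\pi\|_1\le2\eta+2\eps$. So $V(\one_s)=1$ implies robustness. It also implies that $s$ is a BIBCE, because $G$ is a $0$-elaboration of itself and \eqref{eq:ob} is preserved under limits. The converse is immediate. \hfill$\square$

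\section{Proofs for Section \ref{sec:main}}

\subsection{Proof of Theorem \ref{thm:undec}}

Let $d=18$, let $\Delta$ be the probability simplex in $\R^d$, and let $\alpha=(1,0,\dots,0)-\one/d$. An \emph{instance} consists of rational column-stochastic $d\times d$ matrices $M_1,M_2$ and a rational $p^0\in\Delta$. It is \emph{positive} if $\alpha\cdot Mp^0>0$ for some finite, possibly empty, product $M$ of these matrices. No algorithm decides whether an instance is positive \citep[Theorem 1(c)]{rote24}.

\paragraph{The game.} Write $|\cdot|$ for the $\ell_1$ norm. Let $M_3$ be the matrix all of whose columns are $p^0$, and let $\mathcal C=\{\zeta\in\R^d_+\mid\alpha\cdot\zeta\le0\}$. For $j\in\mathbb Z_4$, let $R_j\zeta\in(\R^d)^{\mathbb Z_4}$ have block $j$ equal to $2\zeta$ and block $j+k$ equal to $M_k\zeta$ for $k=1,2,3$. Define
\[
Y=\big\{y\in[-5,5]^{4d}\ \big|\ y\cdot R_j\zeta\le8|\zeta|\text{ for all }j\text{ and all }\zeta\in\mathcal C\big\},\qquad H(\ell)=\max_{y\in Y}y\cdot\ell .
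\]
It is enough to impose the inequalities on the extreme rays of the fixed cone $\mathcal C$. So $Y$ is a rational polytope with a bounded number of vertices, all computable from the instance. It contains $y^0=\one$, since $|R_j\zeta|=5|\zeta|$. List $y^0$ and the vertices as $(y^q)_{q\in\mathbb Z_N}$, with repetitions so that $N$ is the same for all instances.

There are four \emph{active} players $i\in\mathbb Z_4$ with actions $\{0,1,\dots,d\}$. There are also two \emph{passive} players with actions $\mathbb Z_N$ and zero payoffs. Let $q$ be the sum of the passive players' actions. An active player receives $0$ from action $0$, and from action $k\ge1$ receives
\[
1-y^q_{ik}\,\one_{\{\text{the other three active players choose }0\}} .
\]
The profile $a^*=(0,\dots,0)$ is a Nash equilibrium. Let $B$ be the set of profiles in which all active players choose $0$.

For a label of an active player, write $\ell_i=(L_i(0,k))_{k=1}^d$. At a profile with $a_i=0$,
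\begin{equation}\label{eq:slack}
L_iu_i(a)=\one_B(a)\,y_i^q\cdot\ell_i-|\ell_i| .
\end{equation}

\begin{claim}\label{cl:H}
For $\ell\in\R_+^{4d}$ and each $j$, we have $H(\ell)\ge4|\ell_j|$, with equality if and only if $\ell\in R_j\mathcal C$.
\end{claim}

\begin{proof}
By linear programming duality,
\[
H(\ell)=\min\Big\{8\sum_k|\zeta_k|+5|r|\ \Big|\ \ell=\sum_kR_k\zeta_k+r,\ \zeta_k\in\mathcal C\Big\}.
\]
At a minimizer, $|\ell_j|\le|\zeta_j|+\sum_k|\zeta_k|+|r|$. Therefore $H(\ell)-4|\ell_j|\ge4\sum_{k\ne j}|\zeta_k|+|r|$. This gives the inequality and the ``only if'' part. Conversely, if $\ell=R_j\zeta$, then $H(\ell)\le8|\zeta|=4|\ell_j|$.
\end{proof}

\begin{claim}\label{cl:no}
If the instance is not positive, then $V(\one_B)=0$. Hence no set of correlated equilibria supported on $B$ is robust.
\end{claim}

\begin{proof}
Suppose that $\one_B$ has a certificate with value $v>0$ and bound $K$. For active players, consider standard labels whose only nonzero rates are $\ell_i$. Let $x_i(\ell_i)$ be the probability of action $0$, which is well defined by (C1).

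First give each opponent of $i$ a perturbed label with rate one from every action to action $1$ and no other rates. By (C2) with $f=\one_{\{a_k\ne1\}}$, each opponent $k$ plays $1$. Then (C4) and \eqref{eq:slack} give
\begin{equation}\label{eq:bdd}
|\ell_i|\,x_i(\ell_i)\le K .
\end{equation}

Let $\mathcal O$ be the orbit of $p^0$ under products of $M_1$ and $M_2$. It is invariant under $M_3$ too, and it lies in $\mathcal C$ because the instance is not positive. For $m>0$, put
\[
G(m)=\inf_{i\in\mathbb Z_4,\ p\in\mathcal O}\ m\,x_i(mp)\in[0,K].
\]
Fix $j$ and $p\in\mathcal O$. Apply (C4) with $\ell=R_j(mp)$ and with standard zero labels for the passive players. Here $H(\ell)=8m$ and $\mu(B)\le x_j(2mp)\le K/(2m)$. By \eqref{eq:slack},
\[
v\le\mu(B)+\mu(B)H(\ell)-\sum_i|\ell_i|x_i(\ell_i)\le\frac K{2m}+3\cdot2m\,x_j(2mp)-3G(m).
\]
Taking the infimum over $j$ and $p$ gives $G(2m)\ge G(m)+v/6$ for all $m\ge K/v$. This contradicts the boundedness of $G$. Proposition~\ref{prop:dual}(ii) and Lemma~\ref{lem:sep} complete the proof.
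\end{proof}

\begin{claim}\label{cl:g}
If the instance is positive, there is a continuous $g:\Delta\to(0,\infty)$ such that, for all $m\in\R_+^4\setminus\{0\}$ and $p\in\Delta^4$, with $\ell_i=m_ip_i$,
\begin{equation}\label{eq:g}
\frac{H(\ell)}{\max_i\,m_i/g(p_i)}-\sum_ig(p_i)\ge1 .
\end{equation}
\end{claim}

\begin{proof}
For functions on $\Delta$, let $\mathsf P\xi(p)=\frac13\sum_{k=1}^3\xi(M_kp)$. Let $\chi(p)=\max\{0,\alpha\cdot p\}$. Applying $M_3$ and then an accepted product shows that $\mathsf P^r\chi>0$ on all of $\Delta$ for some $r$. Put $\xi=-\sum_{s=0}^{r-1}\mathsf P^s\chi$. Then $\xi-\mathsf P\xi=\mathsf P^r\chi-\chi$, which is positive on $\Delta\cap\mathcal C$.

Let $\Psi_\delta(m,p)$ be the left side of \eqref{eq:g} for $g=1+\delta\xi$. It is homogeneous of degree zero in $m$, so we restrict it to the compact set where $\max_im_i=1$. By Claim~\ref{cl:H}, $\Psi_0=H-4\ge0$. At a zero of $\Psi_0$, there is a $j$ such that $m_j=1$, the other $m_i$ equal $1/2$, $p_j\in\mathcal C$, and $p_{j+k}=M_kp_j$. At such a point,
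\[
4\xi(p_j)-\sum_i\xi(p_i)=3(\xi-\mathsf P\xi)(p_j)>0 .
\]
So the zeros are covered by the relatively open sets
\[
U_j=\Big\{(m,p)\ \Big|\ m_i<\tfrac34\text{ for all }i\ne j,\ \ 4\xi(p_j)>\sum_i\xi(p_i)\Big\}.
\]
Suppose $\delta>0$ and $\delta\|\xi\|_\infty\le1/10$. On $U_j$, the maximum in \eqref{eq:g} is attained at $j$, and
\[
\Psi_\delta=H(\ell)g(p_j)-\sum_ig(p_i)\ge\delta\Big(4\xi(p_j)-\sum_i\xi(p_i)\Big)>0 .
\]
On the compact complement of $\bigcup_jU_j$, we have $\Psi_0>0$, and $\Psi_\delta\to\Psi_0$ uniformly. So $\Psi_\delta$ has a positive minimum for small $\delta>0$. The left side of \eqref{eq:g} is homogeneous of degree one in $g$, so a large multiple of $1+\delta\xi$ satisfies \eqref{eq:g}.
\end{proof}

\begin{claim}\label{cl:yes}
If the instance is positive, then $a^*$ is robust.
\end{claim}

\begin{proof}
Fix an integer $\Lambda\ge3$ and let $\eta=2/\Lambda$. We construct a certificate for $\one_{a^*}$ with value $1-\eta$. The claim then follows from Theorem~\ref{thm:main}.

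For a standard active player, write $\ell_i=|\ell_i|p_i$ with $p_i\in\Delta$, and put $\nu_i=|\ell_i|/g(p_i)$. Draw $s$ uniformly from $\{1,2,4,\dots,2^{\Lambda-1}\}$ and, independently, $U$ uniformly from $[0,1]$. This player is \emph{told to stay}, and plays $0$, if $U\nu_i\le s$. Given $s$, this has probability $x_i^s=\min\{1,s/\nu_i\}$, and
\begin{equation}\label{eq:stay}
|\ell_i|\,x_i^s\le s\,g(p_i).
\end{equation}
Standard active players who are not told to stay, and all perturbed players, make stationary draws that are independent of everything else. The stationary distribution used is a fixed function of the label. These draws contribute zero to (C4), and they ensure (C2).

A standard passive player always has the marginal that puts weight $1-\eta$ on action $0$ and weight $\eta$ on the uniform distribution. If $S(z)\ne I$, such players draw independently. In that case \eqref{eq:slack} and \eqref{eq:stay} bound the left side of (C4) below by $-24\cdot2^\Lambda\max g$, as required.

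If $S(z)=I$, let $\nu=\max_i\nu_i$ and consider the event $E_0=\{U\nu\le s<\nu\}$. Its probability is $\Lambda^{-1}\sum_{s<\nu}s/\nu\le\eta$. Using extra randomization, enlarge it to an event $E$ of probability exactly $\eta$. Outside $E$, both passive players play $0$. On $E$, they play $c$ and $q-c$, where $c$ is uniform on $\mathbb Z_N$ and independent of everything else. Here $q$ maximizes $y^q\cdot\ell$ on $E_0$, and $q=0$ on $E\setminus E_0$. Each passive player has the stated marginal, so (C1) holds.

Now condition on $s$. If $s\ge\nu$, all active players stay and $q=0$. Then \eqref{eq:slack} is zero, and the profile is $a^*$ unless $E$ occurs. If $s<\nu$, then with probability $s/\nu$ all active players stay and $y^q\cdot\ell=H(\ell)$. Otherwise $q=0$, and each player who stays contributes at least $-|\ell_i|$. By \eqref{eq:stay} and \eqref{eq:g}, the conditional mean of $\sum_iL_iu_i$ is at least
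\[
\frac s\nu H(\ell)-\sum_i|\ell_i|x_i^s\ \ge\ s\Big(\frac{H(\ell)}\nu-\sum_ig(p_i)\Big)\ \ge\ 1 .
\]
The left side of (C4) is therefore at least $\Pr(s\ge\nu)-\eta+\Pr(s<\nu)=1-\eta$.
\end{proof}

The game is computable from the instance. By Claims~\ref{cl:no} and~\ref{cl:yes}, $a^*$ is robust if and only if the instance is positive. This proves the theorem. \hfill$\square$

\subsection{Proof of Corollary \ref{cor:gp}}

For the games just constructed, consider the statement: there is a generalized potential $F$ such that every member of $\calE^F$ is supported on $B$. There are finitely many coverings, so this is a first-order sentence about real numbers with rational coefficients. It is therefore decidable \citep{tarski51}.

By Theorem 1 of \citet{mu25} and Claim~\ref{cl:no}, the statement is false for every instance that is not positive. If it were true for every positive instance, positivity would be decidable. So it is false for some positive instance, and there $a^*$ is robust by Claim~\ref{cl:yes}. \hfill$\square$

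\section{Proofs for Section \ref{sec:super}}

\subsection{Proof of Theorem \ref{thm:super}}

Consider the following finite linear program. Maximize $\E_\pi h$ over $\lambda\ge0$, $h$, and functions $\psi_i(p_i,\omega)$ with $\E_\pi[\psi_i(p_i,\cdot)|t_i]=0$, subject to
\begin{equation}\label{eq:lp}
w(e(p),\omega)+\sum_{(i,b)}\lambda_i(b,p_i,t_i)\,d_i^b(a^{ib}_{-i},\theta)\ge h(\omega)+\sum_i\psi_i(p_i,\omega)
\end{equation}
for all $\omega$, all profiles $p$ of admitted plans, and all descents for $p$. The program is feasible. Averaging the constraints for the empty plans shows that it is bounded. So its value $V^*$ is attained.

For fixed $\lambda$, the dual variables are the distributions $P$ on pairs $(p,\omega)$ that have marginal $\pi$ and satisfy $P(p_i,\omega)=P(p_i,t_i)\pi(\omega|t_i)$. These are exactly the distributions $\rho\circ\pi$ with $\rho\in\mathcal R$. Hence $V^*$ equals the max-min in part (i).

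\medskip\noindent\textbf{Step 1: $V(w)\le V^*$.} Take a certificate $(\mu,h,\psi)$ with value $v$. For a type $t_i$, an admitted plan $p_i$, and positive integers $r_{m_i}>\dots>r_{e(p_i)+1}$, let $z_i$ be the standard label whose only nonzero rates are $L_i(b,c_b)=r_b$. Let $x_i(b)$ be the probability of action $b$ at $(z_i,t_i)$, and put $\lambda^b=r_bx_i(b)$.

The numbers $\lambda^b$ are bounded uniformly in the integers. To see this, give all opponents perturbed labels that force action $0$, as in Claim~\ref{cl:no}. Average (C4) over $\theta$ according to the belief $\beta$ that admits $p_i$. By (C1), $x_i$ does not depend on $\theta$. So $\sum_b\lambda^b\,\E_\beta d_i^b(0_{-i},\theta)$ is bounded below by a constant. Every coefficient is strictly negative and there are finitely many plans. Hence $0\le\lambda^b\le C_1$ for a constant $C_1$.

Fix $\delta>0$. The vector of the numbers $\lambda^b$ and $\psi_i(z_i,\omega)$, where $\omega$ ranges over the points with type $t_i$, lies in a fixed cube. Partition the cube into finitely many cells of diameter at most $\delta$, and color each set of integers $\{r_b\}$ by the cell of its vector. Ramsey's theorem states that any finite coloring of the $k$-element subsets of an infinite set is constant on the $k$-element subsets of some infinite subset. Apply it successively to the finitely many triples $(i,t_i,p_i)$. We obtain an infinite set $\mathcal N$ of integers on which each of these vectors varies by at most $\delta$. Define $\lambda_i(b,p_i,t_i)$ and $\psi_i(p_i,\omega)$ as the entries of the vector for one fixed choice of integers from $\mathcal N$. Then $\lambda\ge0$, and $\psi_i$ has conditional mean zero.

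Now fix $\omega$, $p$ and a descent. Assign integers $r_{ib}\in\mathcal N$ to its steps so that each is at least $1/\delta$ times the next and the last is at least $1/\delta$. Apply (C4) to the resulting labels. Below, $O(\delta)$ hides constants that depend only on $G$, $w$ and the certificate.

If $a_{-i}\not\le a^{ib}_{-i}$, then some opponent $k$ plays an action $b'$ such that $(k,b')$ precedes $(i,b)$. Each such event has probability at most $C_1/r_{kb'}\le C_1\delta/r_{ib}$. Since $d_i^b$ is nondecreasing in $a_{-i}$,
\[
r_{ib}\sum_{a_{-i}}\mu(b,a_{-i}|z,\omega)\,d_i^b(a_{-i},\theta)\le\lambda_i(b,p_i,t_i)\,d_i^b(a^{ib}_{-i},\theta)+O(\delta).
\]
Likewise, $a\le e(p)$ with probability $1-O(\delta)$, so the mean of $w$ is at most $w(e(p),\omega)+O(\delta)$. Thus \eqref{eq:lp} holds with $h-O(\delta)$ in place of $h$. Letting $\delta\to0$ gives $V^*\ge v$. By Proposition~\ref{prop:dual}(ii), $V^*\ge V(w)$.

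\medskip\noindent\textbf{Step 2: a BNE with score at least $V^*-C\eps$.} Fix an optimal $(\lambda,h,\psi)$ and an $\eps$-elaboration, and ignore types of probability zero. Start all standard types at their largest actions and hold all perturbed types at $0$. Visit the standard types one at a time, each infinitely often. Suppose the visited type is at action $b$ and strictly prefers some $c<b$ against the current profile. Then record $c_b=c$ and lower its action to $b-1$. Let $s$ be the pointwise limit profile.

Each standard type has acquired a plan that ends at its action under $s$. By supermodularity, the plan is admitted by the type's own belief about $\phi(\bar\theta)$. Give perturbed types the empty plan. Let $X_i$ be the sum, over the steps of player $i$'s realized type, of $\lambda_i(b,p_i,t_i)d_i^b$ evaluated at the opponents' actions on the date of that step. Every step was strictly profitable, so $\bar\E X_i\le0$.

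When all realized types are standard, the dates order their steps into a descent. Then \eqref{eq:lp} gives
\[
w(s(\bar t),\omega)+\sum_iX_i\ge h(\omega)+\sum_i\psi_i(p_i,\omega).
\]
All terms are bounded by constants that do not depend on the elaboration. By Lemma~\ref{lem:est}, $\bar\E\,w(s(\bar t),\omega)\ge V^*-C\eps$.

Against $s$, no standard type strictly prefers a lower action. Otherwise, by dominated convergence, it would have been lowered at some late visit. By supermodularity, the same holds against any strategies that use only actions at least as high as $s$. So a BNE of the game in which each type is confined to actions at least as high as under $s$ is a BNE of the unrestricted game. Since $w$ is nondecreasing, its score is at least $V^*-C\eps$. Steps 1 and 2 prove part (i).

\medskip\noindent\textbf{Step 3: part (ii).} Let $w$ be the indicator of the largest profile. By Lemma~\ref{lem:sep} and part (i), this profile is robust if and only if some $\lambda$ satisfies
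\[
\E_{\rho\circ\pi}F_\lambda\le-\Pr\nolimits_{\rho\circ\pi}(\text{some plan is nonempty})\quad\text{for all }\rho\in\mathcal R .
\]
This inequality makes the empty rule the unique maximizer. Conversely, suppose that the empty rule is the unique maximizer. Then $\E F_\lambda<0$ at every other vertex of the polytope $\mathcal R$. After scaling up $\lambda$, the inequality holds at every vertex, and hence on all of $\mathcal R$. \hfill$\square$

\subsection{Proof of Corollary \ref{cor:mp}}

The ``if'' part is due to \citet[Section 6.2]{mu25}. For the converse, let $\gamma$ range over nonempty sequences of distinct players. For $i\in\gamma$, let $d_i(\gamma,\theta)$ be the value of $d_i$ when the players before $i$ choose $0$ and all other opponents choose $1$. For $i\notin\gamma$, put $d_i(\gamma,\theta)=0$. By the minimax theorem, one of two cases holds.

In the first case, some $\lambda\in\R_+^n$ satisfies $\sum_i\lambda_id_i(\gamma,\theta)>0$ for all $\gamma$ and $\theta$. There are finitely many inequalities, so we may take every $\lambda_i>0$. Put $\Phi(\one,\theta)=0$ and, for $a\ne\one$,
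\[
\Phi(a,\theta)=-\min_\gamma\sum_i\lambda_id_i(\gamma,\theta)<0,
\]
where $\gamma$ ranges over the orderings of $\{i\mid a_i=0\}$. Appending $i$ to an optimal ordering for $(1,a_{-i})$ gives
\[
-\Phi((0,a_{-i}),\theta)\le-\Phi((1,a_{-i}),\theta)+\lambda_id_i(a_{-i},\theta).
\]
So $\Phi$ is a monotone potential.

In the second case, some distribution $Q$ on pairs $(\gamma,\theta)$ satisfies $\E_Qd_i\le0$ for all $i$. Name two of each player's types $0$ and $1$. Let $\pi$ be the law of $(t,\theta)$ under $Q$, where $t_i=1$ exactly when $i\in\gamma$.

If type $1$ of player $i$ has positive probability, then $d_i(\gamma,\theta)\le0$ at some point in the support of $Q$ with $i\in\gamma$. By supermodularity and nondegeneracy, $d_i(0_{-i},\theta)<0$, so the one-step plan is admitted. Let $\rho$ give this plan to each type $1$ and the empty plan to each type $0$. This rule is belief-invariant and differs from the empty rule. For any weights, let $\lambda_i$ denote the weight on the step of player $i$'s type $1$. Using $\gamma$ as the descent gives
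\[
\E_{\rho\circ\pi}F_\lambda\ge-\sum_i\lambda_i\E_Qd_i\ge0 .
\]
By Theorem~\ref{thm:super}(ii), $\one$ is not robust under $\pi$.

The conclusion is the same if only non-redundant priors are allowed. Every $\eps$-elaboration of a game is also an $\eps$-elaboration of its non-redundant representation, so $\one$ is not robust in that representation either. \hfill$\square$

\begin{thebibliography}{99}\small

\bibitem[Blondel and Tsitsiklis(2000)]{bt00} Blondel, V. D., and J. N. Tsitsiklis (2000). The boundedness of all products of a pair of matrices is undecidable. \emph{Systems \& Control Letters} 41, 135--140.

\bibitem[Brooks and Du(2024)]{bd24} Brooks, B., and S. Du (2024). On the structure of informationally robust optimal mechanisms. \emph{Econometrica} 92, 1391--1438.

\bibitem[Fan(1957)]{fan57} Fan, K. (1957). Existence theorems and extreme solutions for inequalities concerning convex functions or linear transformations. \emph{Mathematische Zeitschrift} 68, 205--216.

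\bibitem[Hart and Schmeidler(1989)]{hs89} Hart, S., and D. Schmeidler (1989). Existence of correlated equilibria. \emph{Mathematics of Operations Research} 14, 18--25.

\bibitem[Hoshino and Ui(2026)]{hu26} Hoshino, T., and T. Ui (2026). A unique potential maximizer need not be robust. arXiv:2612.40977.

\bibitem[Kajii and Morris(1997)]{km97} Kajii, A., and S. Morris (1997). The robustness of equilibria to incomplete information. \emph{Econometrica} 65, 1283--1309.

\bibitem[Liu(2015)]{liu15} Liu, Q. (2015). Correlation and common priors in games with incomplete information. \emph{Journal of Economic Theory} 157, 49--75.

\bibitem[Moran et al.(1985)]{msm85} Moran, S., M. Snir, and U. Manber (1985). Applications of Ramsey's theorem to decision tree complexity. \emph{Journal of the ACM} 32, 938--949.

\bibitem[Morris et al.(2024)]{mot24} Morris, S., D. Oyama, and S. Takahashi (2024). Implementation via information design in binary-action supermodular games. \emph{Econometrica} 92, 775--813.

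\bibitem[Morris and Ui(2005)]{mu05} Morris, S., and T. Ui (2005). Generalized potentials and robust sets of equilibria. \emph{Journal of Economic Theory} 124, 45--78.

\bibitem[Morris and Ui(2025)]{mu25} Morris, S., and T. Ui (2025). Incomplete information robustness. arXiv:2502.19075, version of September 2026.

\bibitem[Myerson(1997)]{my97} Myerson, R. B. (1997). Dual reduction and elementary games. \emph{Games and Economic Behavior} 21, 183--202.

\bibitem[Nasu and Honda(1969)]{nh69} Nasu, M., and N. Honda (1969). Mappings induced by PGSM-mappings and some recursively unsolvable problems of finite probabilistic automata. \emph{Information and Control} 15, 250--273.

\bibitem[Nau and McCardle(1990)]{nm90} Nau, R. F., and K. F. McCardle (1990). Coherent behavior in noncooperative games. \emph{Journal of Economic Theory} 50, 424--444.

\bibitem[Oyama and Takahashi(2020)]{ot20} Oyama, D., and S. Takahashi (2020). Generalized belief operator and robustness in binary-action supermodular games. \emph{Econometrica} 88, 693--726.

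\bibitem[Oyama and Takahashi(2024)]{ot24} Oyama, D., and S. Takahashi (2024). Robustness in binary-action supermodular games revisited. Working paper, University of Tokyo.

\bibitem[Pram(2019)]{pram19} Pram, K. (2019). On the equivalence of robustness to canonical and general elaborations. \emph{Journal of Economic Theory} 180, 1--10.

\bibitem[Rote(2024)]{rote24} Rote, G. (2024). Probabilistic finite automaton emptiness is undecidable for a fixed automaton. arXiv:2412.05198.

\bibitem[Tarski(1951)]{tarski51} Tarski, A. (1951). \emph{A Decision Method for Elementary Algebra and Geometry}. University of California Press.

\bibitem[Ui(2001)]{ui01} Ui, T. (2001). Robust equilibria of potential games. \emph{Econometrica} 69, 1373--1380.

\end{thebibliography}

\end{document}
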